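\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bbe}{\boldsymbol{\beta}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bta}{\boldsymbol{\tau}}
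\newcommand{\DD}{\mathcal{D}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Pairs of quadratic forms in seven variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the number of
integer zeros of any non-singular pair of quadratic forms in seven
variables. The proof assumes the Riemann hypothesis for quadratic
Dirichlet $L$-functions and for the $L$-functions of curves of genus two.
Under this hypothesis the Manin--Peyre conjecture follows for every smooth
intersection of two quadrics in $\PP^6$ over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

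Let $\F=(F_1,F_2)$ be a pair of integral quadratic forms in $n$ variables,
and let $X\subset\PP^{n-1}$ be the variety $\F=\zero$. The
Hardy--Littlewood heuristic predicts that the number of integer zeros of
size at most $P$ is asymptotic to a constant multiple of $P^{n-4}$. We ask
how small $n$ may be taken in such a formula when $X$ is smooth and of
codimension $2$.

One instance of this counting problem is the sum of
$r(L_1(\y))\cdots r(L_4(\y))$ over $\y\in\Z^2$, where the $L_i$ are linear
forms and $r$ counts representations as a sum of two squares. It was
studied by Heath-Brown \cite{hb03} and by de la Bret\`eche and Browning
\cite{bb}. Eliminating $\y$ from the equations $L_i(\y)=s_i^2+t_i^2$ leaves
a special singular pair of quadratic forms in eight variables. Their
estimates, which exploit the fact that $r$ is a divisor sum, led to the
Manin conjecture for a family of Ch\^atelet surfaces \cite{bbp}.

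For smooth $X$ more variables have been needed. Improving on the general
theorem of Birch \cite{birch}, Munshi \cite{munshi} treated $n\geq 11$. Li,
Rydin Myerson and Vishe \cite{lrv} reached $n\geq 10$, and also $n=9$ under
the Lindel\"of hypothesis for Dirichlet $L$-functions. Nine variables had
been obtained by Cook \cite{cook} for diagonal forms and by Vishe
\cite{vishe} over $\FF_q(t)$, and this threshold is the subject of recent
work of Kim and Yeon \cite{ky} on general systems. It is a natural
threshold, because a quadratic exponential sum typically has size
$P^{n/2}$, which is smaller than $P^{n-4}$ only for $n\geq 9$. Algebraic
methods go further for the Hasse principle. This is known for $n\geq 9$ by
Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{css}, for $n=8$ by
Heath-Brown \cite{hb18}, and for $n=7$ by Wei \cite{wei}. Those methods do
not count solutions.

We will obtain the asymptotic formula for $n=7$, where the main term is
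smaller than $P^{n/2}$ by a factor $P^{1/2}$. The result is conditional. We
write \textsf{GRH} for the following two standard conjectures:
\begin{enumerate}
\item[(i)] the $L$-function of a quadratic Dirichlet character has no zero
with $\Re s>1/2$;
\item[(ii)] for every smooth projective curve $C/\Q$ of genus $2$, the
completed Hasse--Weil $L$-function, normalised to have centre $s=1/2$, is
entire of order $1$, satisfies its usual functional equation, and has no
zero with $\Re s>1/2$.
\end{enumerate}
Meromorphic continuation and the functional equation in (ii) are known
\cite{bcgp}.

From now on $n=7$ and $X$ is smooth of codimension $2$. There is no loss in
supposing that $F_i(\x)=\x^TM_i\x$ for symmetric integer matrices $M_i$. By
a \emph{plane} we mean a three-dimensional vector subspace on which $\F$
vanishes. There are finitely many. One that is defined over $\Q$ contains
$\gg P^3$ integer points of size at most $P$, so that it has to be removed.
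Let $\mathcal{P}$ be the union of the rational planes, which may be empty.
For $w\in C_c^\infty(\R^7)$ put
$$
N_w(P):=\sum_{\substack{\x\in\Z^7\setminus\mathcal{P}\\ \F(\x)=\zero}}w(\x/P).
$$
The singular series and the singular integral are
$$
\Sing:=\prod_p\lim_{j\to\infty}
\frac{\#\{\bb \bmod p^j: p^j\mid\F(\bb)\}}{p^{5j}},\qquad
\J(w):=\int_{\R^2}\int_{\R^7}w(\x)e(\bbe\cdot\F(\x))\dd\x\dd\bbe.
$$

\begin{thm}\label{t1}
Assume \textsf{GRH}. For any non-singular pair of integral quadratic forms
in seven variables, any $w\in C_c^\infty(\R^7)$ and any $\ve>0$, we have
$$
N_w(P)=\Sing\,\J(w)P^3+O(P^{3-1/23+\ve}).
$$
\end{thm}

No genericity condition is imposed. In particular non-singular pairs of
diagonal forms are included.

\begin{cor}
Assume \textsf{GRH}. Let $X\subset\PP^6$ be a smooth intersection of two
quadrics over $\Q$, and measure heights by any norm on $\R^7$. Then $X$ has
$(c_X+o(1))B^3$ rational points of height at most $B$ outside its rational
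planes, where $c_X$ is the constant predicted by Peyre. One has $c_X>0$
precisely when $X$ is everywhere locally soluble.
\end{cor}

To describe the proof, take parameters
\begin{equation}\label{range}
P^{7/5}\leq D\leq P^{3/2},\qquad H:=P^2/D.
\end{equation}
Let $\omega(y):=D^{-1}\omega_0(y/D)$, where $\omega_0\geq 0$ is a fixed
smooth function of integral $1$ supported in $(1,2)$. If $d\mid\F(\x)$,
then either $\F(\x)=\zero$ or $\F(\x)=d\m$ for a non-zero $\m\in\Z^2$. Hence
\begin{equation}\label{switch}
\Big(\sum_d\omega(d)\Big)\sum_{\F(\x)=\zero}w(\x/P)=S_1-S_2,
\end{equation}
where
$$
S_1:=\sum_d\omega(d)\sum_{d\mid\F(\x)}w(\x/P),\qquad
S_2:=\sum_{\m\neq\zero}\sum_d\omega(d)\sum_{\F(\x)=d\m}w(\x/P).
$$
Switching divisors in this way goes back to Duke, Friedlander and Iwaniec
\cite{dfi}. In two dimensions it is the basis of the delta symbol in
\cite{lrv}; see also Leung and Pandey \cite{lp}. In \cite{lrv} the smooth
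weight is attached to $\m$, and the moduli have size $P^{4/3}$. For us it
is important to attach the weight to $d$ and to take $D$ appreciably larger.

A kernel vector of a singular member of the pencil spanned by $M_1,M_2$
will be called a \emph{vertex}. We say that $w$ is \emph{normalised} if its
Fourier transform $\widehat w$ vanishes at the origin and on the hyperplane
$\bv^\perp$ for every rational vertex $\bv$. This can always be arranged by
altering $w$ away from $X$. Doing so suppresses terms in $S_1$ and $S_2$
that may be as large as the main term, or larger.

\begin{thm}\label{t2}
Assume part \textup{(ii)} of \textsf{GRH}, and let $w$ be normalised. Then
$$
S_1=\sum_{\x\in\Z^7\cap\mathcal{P}}w(\x/P)+O(D^{49/32}P^{3/4+\ve}).
$$
\end{thm}

\begin{thm}\label{t3}
Assume part \textup{(i)} of \textsf{GRH}, and let $w$ be normalised. Then
$$
S_2=-\Sing\,\J(w)P^3+O(H^{7/2}P^{1+\ve}).
$$
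\end{thm}

Both error terms are $O(P^{3-1/23+\ve})$ when $D=P^{232/161}$. The
deduction of Theorem \ref{t1} and its corollary is completed in
\S\ref{s:const}.

Poisson summation in $S_1$ produces the coefficients of $1/L(s,C_\bu)$,
where $C_\bu$ is the curve of genus $2$ attached to the hyperplane section
$\bu\cdot\x=0$ of $X$. This use of Hasse--Weil $L$-functions follows the
work of Hooley \cite{hooley} and Heath-Brown \cite{hb98} on cubic forms.
Our extraction of the planes from the dual variety is modelled on
\cite{hb98} and on Wang \cite{wang}. The sum $S_2$ is an average of
counting functions for single quadrics, to which we apply the delta method
and sum over the modulus. In both cases most of the work concerns moduli
and frequencies for which no $L$-function helps. The hypothesis \textsf{GRH}
enters only through Lemma \ref{grh}, and we have not been able to remove it.

\begin{notat}
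Implied constants may depend on $\F$, $w$ and $\ve$, and the value of $\ve$
may change from line to line. Bounds containing an exponent $N$ hold for
every fixed $N>0$. We write $e(z)=\exp(2\pi iz)$ and $e_r(z)=e(z/r)$, and
$\nu_p$ is the $p$-adic valuation. A non-zero $\bu\in\Z^7$ is always
written $\bu=\ell\bu_0$, with $\ell\geq1$ and $\bu_0$ primitive. We often
use that only $O(P^\ve)$ integers up to $P^{O(1)}$ are composed of primes
dividing a given non-zero integer of size $P^{O(1)}$.
\end{notat}

\section{The geometry of the pencil}

For $\bt=(t_1,t_2)$ put $M_\bt:=t_1M_1+t_2M_2$ and $F_\bt:=\bt\cdot\F$.
Define the binary forms
$$
\Delta(\bt):=\det M_\bt,\qquad G_\bu(\bt):=-\bu^T\adj(M_\bt)\bu,
$$
of degrees $7$ and $6$. The discriminant $\DD(\bu)$ of $G_\bu$ is a form of
degree $20$ in $\bu$.

In characteristic other than $2$, an intersection of two quadrics is smooth
of codimension $2$ if and only if the determinant of its pencil is non-zero
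and separable \cite[Proposition 2.1]{reid}. Thus over $\overline\Q$ we have
$\Delta=L_1\cdots L_7$ with pairwise non-proportional linear forms $L_i$.
The corresponding vertices $\bv_1,\dots,\bv_7$ form a basis diagonalising
the pencil, and $\F(\bv_i)\neq\zero$. After scaling them we have
\begin{equation}\label{diag}
G_\bu=\sum_{i=1}^7(\bu\cdot\bv_i)^2\prod_{j\neq i}L_j.
\end{equation}
The seven products form a basis for the binary sextics. Hence
$\bu\mapsto G_\bu$ is a finite surjective map with at most $2^7$ points in
each fibre, and $G_\bu\neq0$ for $\bu\neq\zero$. Moreover $L_i\mid G_\bu$
if and only if $\bu\cdot\bv_i=0$.

Up to a non-zero square factor, $-G_\bu(\bt)$ is the determinant of the
restriction of $F_\bt$ to $\bu^\perp$. It follows that $\DD(\bu)=0$ if and
only if this hyperplane is tangent to $X$. When we say that the form
$G_\bu$ is a square, we mean over $\overline\Q$ unless otherwise stated.
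The $\bu$ with this property form a cone of dimension $4$.

\begin{lem}\label{geom}
\textup{(i)} If $\Pi$ is a plane and $\bu\in\Pi^\perp$, then $G_\bu$ is a
square. It is a square over $\Q$ if $\Pi$ and $\bu$ are rational. There are
only finitely many planes.

\textup{(ii)} Any linear subspace of dimension at least $4$ on which $\DD$
vanishes is $\Pi^\perp$ for some plane $\Pi$.

\textup{(iii)} The form $\DD$ vanishes to order at most $10$ at any
$\bu\neq\zero$.
\end{lem}

\begin{proof}
In (i) we have $\Pi\subset\bu^\perp$. The matrix of $F_\bt$ on $\bu^\perp$
therefore has a vanishing $3\times3$ diagonal block, and its determinant is
minus a square. Each $\Pi^\perp$ is thus a component of the cone just
mentioned, which gives finiteness.

For (ii), let $W$ be such a subspace, of dimension $\delta$. By Bertini's
theorem the hyperplane defined by a general $\bu\in W$ is tangent to $X$ at
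a point of the base locus $X\cap\PP(W^\perp)$. The hyperplanes tangent at a
given point form a line. Hence
$$
\delta-1\leq1+\dim\big(X\cap\PP(W^\perp)\big)\leq7-\delta.
$$
This forces $\delta=4$ and $\PP(W^\perp)\subset X$.

For (iii), choose an affine coordinate in which $G_\bu$ has degree $6$. The
discriminant of $G_\bu+z$ then has degree exactly $5$ in $z$, so that the
discriminant vanishes to order at most $5$ at $G_\bu$. By \eqref{diag}
there are local analytic coordinates in which $\bu\mapsto G_\bu$ acts on
each coordinate as $y\mapsto y$ or $y\mapsto y^2$. Such a map at most
doubles the order of vanishing.
\end{proof}

\begin{lem}\label{growth}
Let $Y\subset\{\DD=0\}$ be a fixed closed cone defined over $\Q$, of
dimension at most $\delta$, where $\delta\geq4$. If $\delta=4$, omit from
$Y$ the spaces $\Pi^\perp$ with $\Pi$ a rational plane. Then $Y$ contains
$O(B^{\delta-1+\ve})$ integer vectors of length at most $B$.
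\end{lem}

\begin{proof}
Salberger \cite{sal} has shown that an integral projective variety $V/\Q$
of degree at least $2$ has $O_{V,\ve}(B^{\dim V+\ve})$ rational points of
height at most $B$. The components of degree $1$ are covered by Lemma
\ref{geom}(ii).
\end{proof}

A prime is \emph{good} if it is odd and does not divide the discriminant of
$\Delta$, and \emph{bad} otherwise. The discussion preceding Lemma
\ref{geom} applies modulo any good prime. We write $C_p$ for a non-negative
integer that depends only on $\F$ and $p$ and is zero for good $p$. Its
value may vary. For primitive $\bu$ the content of $G_\bu$ has valuation at
most $C_p$. For primitive $\bt$ the same is true of six of the seven
elementary divisors of $M_\bt$. At bad primes both facts follow by
compactness.

\section{The exponential sums}

For $\bt\in\PP^1(\Z/r\Z)$ and $\bu\in\Z^7$ define
$$
T_r(\bt,\bu):=\sum_{\substack{\rho\bmod r\\(\rho,r)=1}}\sum_{\bb\bmod r}
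e_r(\rho F_\bt(\bb)+\bu\cdot\bb),\qquad
\la_\bu(d):=d^{-5/2}\sum_{\substack{\bb\bmod d\\ d\mid\F(\bb)}}e_d(\bu\cdot\bb).
$$
Both sums are unchanged when $\bu$ is multiplied by a unit, and so both are
multiplicative in the modulus. Give $\PP^1(\Z_p)$ its invariant probability
measure. Since $\Delta$ is separable, at least half of each residue class
modulo $p^j$ consists of points with $\nu_p(\Delta(\bt))\leq j+C_p$. Thus
the next lemma applies to every class.

\begin{lem}\label{gauss}
Let $j\geq1$ and $\bt\in\PP^1(\Z_p)$, and suppose that
$v:=\nu_p(\Delta(\bt))\leq j+C_p$. Put $T=T_{p^j}(\bt,\bu)$. Then
\begin{enumerate}
\item[(i)] $T\ll p^{(9j+v)/2}$;
\item[(ii)] $T=0$ unless $\nu_p(G_\bu(\bt))\geq j+v-1-C_p$;
\item[(iii)] $T\ll p^{4j}\max\{|G_\bu(\bt)|_p,p^{-j-v}\}^{-1/2}$;
\item[(iv)] $T=0$ if $p$ is good, $\bu=\zero$ and $j-v$ is odd.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S(\rho)$ be the sum over $\bb$, and let $\mathcal{K}$ be the kernel of
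$2M_\bt$ modulo $p^j$. Then
$|S(\rho)|^2\leq p^{7j}\#\mathcal{K}\ll p^{7j+v}$, which proves (i).

Suppose that $S(\rho)\neq0$ for some $\rho$. Translating $\bb$ by elements
of $\mathcal{K}$ shows that $2\bu$ is orthogonal to $\mathcal{K}$ modulo
$p^j$. Hence $2\bu\in2M_\bt\Z_p^7+p^j\Z_p^7$, and so
$\y:=M_\bt^{-1}\bu$ lies in $p^{-C_p}\Z_p^7$. Regard $e(\cdot)$ as a
character of $\Q_p/\Z_p$. Since $F_\bt(\y)=-G_\bu(\bt)/\Delta(\bt)$,
completing the square gives
$$
S(\rho)=e\Big(\frac{G_\bu(\bt)}{4\rho p^j\Delta(\bt)}\Big)S^*(\rho),\qquad
S^*(\rho):=p^{7j}\int_{\y/(2\rho)+\Z_p^7}e\big(p^{-j}\rho F_\bt(\bb)\big)\dd\bb,
$$
for every $\rho\in\Z_p^*$. Scaling $\bb$ shows that
$S^*(\rho\kappa^2)=S^*(\rho)$ if $\kappa\equiv1\bmod p^{1+C_p}$, and for
every unit $\kappa$ if $p$ is good. Averaging $\rho$ over cosets of
$1+p^{1+C_p}\Z_p$ proves (ii).

Part (iii) follows from (i) and (ii), unless $p$ is good and
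$\nu_p(G_\bu(\bt))=j+v-1$. In that case the exponential factor is
$e_p(a\bar\rho)$ with $p\nmid a$. Its sum over either square class of
$\rho$ is $O(p^{j-1/2})$, which saves the required factor $p^{1/2}$. For
(iv) we diagonalise $F_\bt$ over $\Z_p$ and find that
$S(\rho)=(\frac\rho p)^{7j-v}S(1)$.
\end{proof}

\begin{lem}\label{prime}
Let $p$ be good, with $p\nmid\bu$.
\begin{enumerate}
\item[(i)] If $p\nmid\Delta(\bt)$ then
$T_p(\bt,\bu)=p^4(\frac{G_\bu(\bt)}{p})$. If $\bt$ is not a multiple root
of $G_\bu$ modulo $p$, then $T_p(\bt,\bu)\ll p^4$.
\item[(ii)] If no root of $\Delta$ modulo $p$ is a multiple root of
$G_\bu$, then
$$
\la_\bu(p)=p^{-1/2}\sum_{\bt\in\PP^1(\FF_p)}\Big(\frac{G_\bu(\bt)}{p}\Big)+O(p^{-1/2}).
$$
\item[(iii)] If $p\nmid\DD(\bu)$ then $\la_\bu(p^j)=0$ for $j\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N_0$ and $N_1$ count the zeros of $F_\bt$ on $\FF_p^7$ and on
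$\bu^\perp$, and let $r_0,r_1$ be its ranks on these spaces. By homogeneity
$T_p=p(pN_1-N_0)/(p-1)$. The usual formula for the number of zeros of a
quadratic form gives
$$
T_p=\epsilon_1p^{7-r_1/2}-\epsilon_0p^{7-r_0/2}.
$$
Here $\epsilon_i=0$ if $r_i$ is odd, and otherwise $\epsilon_i$ is the
Legendre symbol of the signed discriminant. We always have $r_0\geq6$. If
$r_0=7$, or if $\bt$ is not a multiple root of $G_\bu$, then $r_1\geq5$.
This proves (i). Part (ii) follows because
$\la_\bu(p)=p^{-9/2}\sum_\bt T_p(\bt,\bu)$.

For (iii), translate a zero $\bb$ by $p^{j-1}\y$, with $\y$ orthogonal
modulo $p$ to $M_1\bb$ and $M_2\bb$. The sum over $\y$ vanishes unless
$\bu$ lies in the span of these vectors modulo $p$. That would make
$\bu^\perp$ tangent to the reduction of $X$.
\end{proof}

For the remaining prime powers we introduce
$$
\Lambda_p(\bu;j):=\int_{\PP^1(\Z_p)}
\max\{|G_\bu(\bt)|_p,\,p^{-j}|\Delta(\bt)|_p\}^{-1/2}\dd\bt.
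$$

\begin{lem}\label{local}
For $\bu=\ell\bu_0\neq\zero$ and $j\geq1$ we have
$$
\la_\bu(p^j)\ll|\ell|_p^{-2}p^{j/2}\Lambda_p(\bu_0;j)\ll|\ell|_p^{-2}p^{j-1/2}.
$$
If $p$ is good and $p\nmid\Res(\Delta,G_\bu)$, then
$\la_\bu(p^j)\ll p^{j-1}$ for $j\geq2$.
\end{lem}

\begin{proof}
Put $\nu=\nu_p(\ell)$. Detecting the congruence with additive characters
gives
$$
\la_\bu(p^j)=p^{-9j/2}\sum_{0\leq i\leq\min\{j,\nu\}}p^{7i}
\sum_{\bt\in\PP^1(\Z/p^{j-i}\Z)}T_{p^{j-i}}(\bt,p^{-i}\bu).
$$
By Lemma \ref{gauss}(iii), or trivially if $i=j$, the inner sum is
$$
\ll p^{5(j-i)}\Lambda_p(p^{-i}\bu;j-i)\leq p^{5(j-i)+\nu-i}\Lambda_p(\bu_0;j).
$$
This proves the first bound. For good $p$, the integrand in
$\Lambda_p(\bu_0;j)$ equals $1$ outside at most six residue classes modulo
$p$. The integral of $|\Delta|_p^{-1/2}$ over a class is $O(p^{-1/2})$, and
it is $O(p^{-1})$ if $\Delta$ is a unit there. For bad $p$ we need only the
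integrability of $|\Delta|_p^{-1/2}$. The other bounds follow.
\end{proof}

We end this section with the two consequences of \textsf{GRH} that we need.

\begin{lem}\label{grh}
Let $E\geq1$, and let $\la$ be a multiplicative function supported on
square-free integers coprime to $E$. Suppose that one of the following
holds for all $p\nmid E$:
\begin{enumerate}
\item[(i)] $\la(p)=\chi(p)$, for a non-principal real character $\chi$
modulo $E$;
\item[(ii)] $\la(p)=p^{-1/2}(\#C(\FF_p)-p-1)+O(p^{-1/2})$, for a curve
$C/\Q$ of genus $2$ with good reduction outside $E$.
\end{enumerate}
Then the corresponding part of \textsf{GRH} implies that
$\sum_{n\leq x}\la(n)\ll x^{1/2}(xE)^\ve$.
\end{lem}

\begin{proof}
The Dirichlet series of $\la$ is $L(s,\chi)$ or $1/L(s,C)$, multiplied by
an Euler product that is holomorphic and $O(E^\ve)$ for
$\Re s\geq1/2+\ve$. The conductor of $C$ is $O(E^{O(1)})$, since its
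exponents are bounded \cite{bk}. Under \textsf{GRH} both $L$ and $1/L$ are
$O(E^\ve(1+|s|)^\ve)$ in this half-plane \cite[Theorem 5.19]{ik}. Perron's
formula completes the proof.
\end{proof}

\section{Interpretation of the constant}\label{s:const}

For $n\geq1$ and $\bta\in\PP^1(\Z/n\Z)$ put
$\gamma(n,\bta):=n^{-7}T_n(\bta,\zero)$, and write $n=gs$ with
$g=\gcd(n,\Delta(\bta))$. Let $\mathcal{S}$ be the set of positive integers
with even valuation at every good prime. Parts (i) and (iv) of Lemma
\ref{gauss} give
\begin{equation}\label{gamma}
\gamma(n,\bta)\ll n^{-2+\ve}s^{-1/2},\qquad
\gamma(n,\bta)=0\ \text{ unless }s\in\mathcal{S}.
\end{equation}
Since $\Delta$ has $O(g^\ve)$ roots in $\PP^1(\Z/g\Z)$, there are
$O(n^\ve s)$ points $\bta$ for given $g$ and $s$. Hence
\begin{equation}\label{tail}
\sum_{n>R}\sum_\bta|\gamma(n,\bta)|\ll
R^{-1/2}\sum_g\sum_{s\in\mathcal{S}}g^{-3/2+\ve}s^{-1+\ve}\ll R^{-1/2}.
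\end{equation}
Thus $\sum_{n,\bta}\gamma(n,\bta)$ converges absolutely. Its Euler product
is $\Sing$.

Next define
$$
I(\bbe,\bxi):=\int_{\R^7}w(\x)e(\bbe\cdot\F(\x)-\bxi\cdot\x)\dd\x,\qquad
\eta(\bbe):=\frac{|\Delta(\bbe)|}{|\bbe|^7}.
$$
Six eigenvalues of $M_{\bbe}$ have order $|\bbe|$. The seventh has order
$|\bbe|\eta(\bbe)\asymp\min_L|L(\bbe)|$, where $L$ runs over the real linear
factors of $\Delta$. Squaring and differencing gives
$|I|^2\ll\int_{|\y|\ll1}(1+|M_{\bbe}\y|)^{-N}\dd\y$, whence
\begin{equation}\label{I1}
I(\bbe,\bxi)\ll(1+|\bbe|)^{-3}\big(1+|\bbe|\eta(\bbe)\big)^{-1/2}.
\end{equation}
If $|\bxi|$ exceeds a large constant multiple of $|\bbe|$, then integration
by parts gives
\begin{equation}\label{I2}
I(\bbe,\bxi)\ll(1+|\bxi|)^{-N}.
\end{equation}
By \eqref{I1}, the image of the measure $w(\x)\dd\x$ under $\F$ has density
$$
J(\y):=\int_{\R^2}I(\bbe,\zero)e(-\bbe\cdot\y)\dd\bbe.
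$$
This function has compact support and is H\"older continuous of every
exponent less than $1$. We have $\J(w)=J(\zero)$.

\begin{proof}[Deduction of Theorem \ref{t1}]
Suppose that $\F(\bv)\neq\zero$. For large $R$ the support of
$w(\x-R\bv)$ does not meet the cone $\F=\zero$. Replacing $w(\x)$ by
$w(\x)-w(\x-R\bv)$ therefore changes neither $N_w(P)$ nor $\J(w)$, and it
multiplies $\widehat w(\bxi)$ by $1-e(-R\bv\cdot\bxi)$. We do this in turn
for each rational vertex and for one further $\bv$. The resulting weight is
normalised. Since $\sum_d\omega(d)=1+O(P^{-N})$, the theorem follows from
\eqref{switch} and Theorems \ref{t2} and \ref{t3}, with $D=P^{232/161}$.
\end{proof}

\begin{proof}[Deduction of the corollary]
The functional $w\mapsto\J(w)$ is positive and homogeneous of degree $3$.
It is therefore a measure, namely the Leray measure on $\F=\zero$, and it
gives no mass to the boundary of the unit ball. Let $\J_\infty$ be the
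measure of that ball. We approximate its characteristic function from above
and below by smooth weights, and then apply M\"obius inversion. This gives
the asymptotic formula with $c_X=\Sing\J_\infty/(2\zeta(3))$. For a smooth
complete intersection of dimension at least $3$, this Hardy--Littlewood
constant is Peyre's constant \cite[\S5]{peyre}. The criterion for
positivity follows from \eqref{tail} and the smoothness of $X$.
\end{proof}

\section{Large local factors}

For primitive $\bu$ with $\DD(\bu)\neq0$, put
$$
\Lambda(\bu):=\max_{d\leq2D}\prod_{p^j\|d}\Lambda_p(\bu;j).
$$
This quantity measures the loss in $S_1$ at the primes dividing $\DD(\bu)$.
Our pointwise bounds for it are too weak, and so we estimate it on average.

\begin{lem}\label{average}
For $1\leq B\leq P$ we have
$$
\sum_{|\bu|\leq B}\Lambda(\bu)\ll P^\ve\big(B^7+B^{25/4}D^{9/32}\big),
$$
where the sum is over primitive $\bu$ with $\DD(\bu)\neq0$.
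\end{lem}

\begin{proof}
We first attach to each $\bu$ positive integers $a,b$ such that
\begin{enumerate}
\item[(a)] $\Lambda(\bu)\ll P^\ve a^{1/2}$ and $ab\leq2D$;
\item[(b)] $a^6\mid\DD(\bu)$, and modulo each $p\mid a$ the form $G_\bu$ is
zero or has a root of multiplicity at least $3$;
\item[(c)] the restriction of $G_\bu$ to some sublattice of index $b$ in
$\Z^2$ has all its coefficients divisible by $ab^2$, and every good prime
dividing $a$ divides $b$.
\end{enumerate}

Let $d$ attain the maximum, and let $p^j\|d$. Over $\overline\Q_p$ write
$G_\bu=\kappa g_1\cdots g_6$, where the $g_i$ are linear forms of content
$1$ and $0\leq\nu_p(\kappa)\leq C_p$. Factor $\Delta$ in the same way. For
$\bt$ not a root of $G_\bu\Delta$, let $s(\bt)$ be the least integer that is
at least as large as the valuations at $\bt$ of all thirteen linear
factors. The set where $s(\bt)=s$ has measure $O(p^{-s})$. By separability
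$\nu_p(\Delta(\bt))\leq s(\bt)+C_p$. The integrand in $\Lambda_p$ is
therefore $O(p^{k(\bt)/2})$, where
$$
k(\bt):=\min\{\nu_p(G_\bu(\bt)),\,j+s(\bt)\}.
$$
The values $s>j$ contribute $O(1)$ in total. Hence
$$
\Lambda_p(\bu;j)\ll(j+1)p^{(k-2s)/2},
$$
where either $k=s=0$, or $(k,s)=(k(\bt),s(\bt))$ for some $\bt$ and $k>2s$.
Put $a=\prod p^{k-2s}$ and $b=\prod p^s$. Then (a) holds, since
$k-s\leq j$.

Suppose that $k>2s$. Order the factors so that the numbers
$s_i=\nu_p(g_i(\bt))$ satisfy $s\geq s_1\geq\dots\geq s_6$. Then
$$
0<k-2s\leq\nu_p(\kappa)+s_3+s_4+s_5+s_6.
$$
The resultant of $g_i$ and $g_{i'}$ has valuation at least
$\min\{s_i,s_{i'}\}$, so that
$$
\nu_p(\DD(\bu))\geq10\nu_p(\kappa)+2\sum_{i=2}^6(i-1)s_i\geq6(k-2s).
$$
These two inequalities give (b). On the lattice $\Z_p\bt+p^s\Z_p^2$ the
content of $g_i$ has valuation at least $s_i$, and so $G_\bu$ is divisible
by $p^k$ there. If $s=0$ then $\nu_p(\kappa)>0$ and $p$ is bad. This proves
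(c).

Let $M(A)$ be the number of $\bu$ in the sum with $a\geq A$. We claim that
\begin{align}
M(A)&\ll P^\ve(B^7A^{-1/2}+B^6),\label{M1}\\
M(A)&\ll P^\ve B^{14}D^9A^{-16}.\label{M2}
\end{align}
The lemma follows from (a) by dyadic summation, using \eqref{M1} for
$A\leq(B^8D^9)^{1/16}$ and \eqref{M2} for larger $A$.

The proof of \eqref{M1} combines the elimination argument of Ekedahl's
sieve \cite{ek} with Lemma \ref{geom}(iii). Write
$\DD(\bu+z\y)=\sum_i\DD_i(\bu,\y)z^i$, and let
$\mathcal{Y}=\{1\}\times\{1,\dots,60\}^6$. For each non-zero
$\bu\in\overline\Q^7$, some $\DD_i(\bu,\cdot)$ with $i\leq10$ is a non-zero
form of degree $i$. It vanishes on at most a sixth of $\mathcal{Y}$. Apply
the Nullstellensatz to each subset of $\mathcal{Y}$ of density exceeding
$1/6$. We obtain a fixed integer $E_0\geq1$ such that, for every primitive
$\bu$ and every $p$, the inequality
\begin{equation}\label{direction}
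\min_{i\leq10}\nu_p(\DD_i(\bu,\y))\leq\nu_p(E_0)
\end{equation}
holds for at least five sixths of the $\y\in\mathcal{Y}$. By averaging, for
each $\bu$ there is a $\y$ such that the part $a'$ of $a$ composed of
primes satisfying \eqref{direction} is at least $a^{5/6}$.

Fix $\y$, and write $\bu=\bu'+z\y$, where $\bu'$ has first coordinate zero.
The $\bu$ for which $G_\bu$ has a triple root form a cone of dimension $5$,
and its projection along $\y$ lies in a hypersurface. By (b) there is
therefore a fixed non-zero integer polynomial $R(\bu')$ that is divisible
by every prime factor of $a$. The case $R(\bu')=0$ accounts for $O(B^6)$
vectors $\bu$. For any other $\bu'$ there are $O(P^\ve)$ possibilities for
$a'$. Fix $\bu'$ and $a'$, and put $f(z)=\DD(\bu'+z\y)$. Suppose that
$p^\alpha\|a'$, with $6\alpha>\nu_p(E_0)$. By (b) and \eqref{direction},
the Newton polygon of $f$ at $z$ supplies a root $\zeta\in\overline\Q_p$
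with
$$
\nu_p(z-\zeta)\geq\big(6\alpha-\nu_p(E_0)\big)/10.
$$
The polynomial $f$ has at most $20$ roots. Hence $z$ lies in one of
$O(P^\ve)$ classes to a modulus $\gg a'^{3/5}\geq A^{1/2}$. This leaves
$O(P^\ve(1+BA^{-1/2}))$ values of $z$, and \eqref{M1} follows.

For \eqref{M2} we count the forms $G_\bu$. The lattice in (c) has index
$b\leq b_0:=2D/A$, and it determines $a$ up to $O(P^\ve)$ choices. Take a
reduced basis with $|\be_1|\leq|\be_2|$ and $|\be_1||\be_2|\asymp b$. Then
$$
G_\bu(x\be_1+y\be_2)=ab^2\sum_{i=0}^6c_ix^{6-i}y^i,\qquad
c_i\ll Y_i:=\frac{B^2|\be_1|^{6-i}|\be_2|^i}{ab^2},
$$
with $c_i\in\Z$. As $\DD(\bu)\neq0$, the coefficients $c_0,c_1$ are not
both zero, and so $Y_1\gg1$. The number of forms is therefore
$$
\ll Y_1^2Y_2\cdots Y_6\ll\frac{|\be_2|}{|\be_1|}\Big(\frac{B^2b}{a}\Big)^7
\ll\frac{b_0}{|\be_1|^2}\Big(\frac{B^2b_0}{A}\Big)^7.
$$
A given $\be_1$ is a basis vector of at most $b_0$ lattices of index at
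most $b_0$. Summing over $\be_1$ gives $M(A)\ll P^\ve b_0^9B^{14}A^{-7}$,
which is \eqref{M2}.
\end{proof}

\section{Proof of Theorem \ref{t2}}

Put $U:=D/P$. Poisson summation gives $S_1=\sum_{\bu\in\Z^7}S_1(\bu)$, with
$$
S_1(\bu):=P^7\sum_d\omega(d)d^{-9/2}\la_\bu(d)\widehat w(P\bu/d).
$$
The terms with $|\bu|>P^\ve U$ are negligible. Since $w$ is normalised,
$S_1(\bu)=0$ if $\bu$ is zero or orthogonal to a rational vertex. By
partial summation
\begin{equation}\label{partial}
S_1(\bu)\ll D^{3/2}U^{-7}\max_{x\leq2D}\Big|\sum_{d\leq x}\la_\bu(d)\Big|.
\end{equation}

\subsection{The case $\DD(\bu)\neq0$}
Write $d=d_1d_2$, where $d_2$ is the part of $d$ composed of bad primes and
primes dividing $\DD(\bu)$. There are $O(P^\ve)$ values of $d_2$, and Lemma
\ref{local} gives $\la_\bu(d_2)\ll P^\ve\ell^2d_2^{1/2}\Lambda(\bu_0)$. By
Lemma \ref{prime}, we may apply Lemma \ref{grh}(ii) to the sum over $d_1$,
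with the curve $C_\bu:y^2=G_\bu(\bt)$. Hence
$$
S_1(\bu)\ll P^\ve D^2U^{-7}\ell^2\Lambda(\bu_0).
$$
By Lemma \ref{average}, these $\bu$ contribute
$$
\ll P^\ve D^2(1+U^{-3/4}D^{9/32})\ll D^{49/32}P^{3/4+\ve}.
$$
All the remaining errors will be $O(P^\ve D^2)$ in the range \eqref{range},
which is acceptable.

\subsection{The case $\DD(\bu)=0$}
Suppose first that $G_\bu$ is not a square and that
$\Res(\Delta,G_\bu)\neq0$. Some defining equation of the locus of squares
does not vanish at $G_\bu$. Hence there is a positive integer
$E\ll P^{O(1)}$ such that
\begin{equation}\label{nonsquare}
G_\bu\text{ is not a square over }\overline\FF_p\text{ for any }p\nmid E.
\end{equation}
We may suppose that $E$ is divisible by the resultant and the bad primes.
For $p\nmid E$, Lemma \ref{prime}(ii) and Weil's bound give
$\la_\bu(p)\ll1$. Together with Lemma \ref{local}, this shows that
\begin{equation}\label{pj}
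\la_\bu(p^j)\ll p^{j-1}\quad(p\nmid E),\qquad
\la_\bu(p^j)\ll|\ell|_p^{-2}p^j\quad(p\mid E),
\end{equation}
for all $j\geq1$. Therefore
$\sum_d|\la_\bu(d)|d^{-1-\ve}\ll P^\ve\ell^2$. By \eqref{partial} and Lemma
\ref{growth} with $\delta=6$, these $\bu$ contribute
$O(P^\ve D^{5/2}U^{-2})$.

For an arbitrary $\bu\neq\zero$, Lemma \ref{local} gives
\begin{equation}\label{crude}
\sum_d|\la_\bu(d)|d^{-3/2-\ve}\ll P^\ve\ell^2,
\end{equation}
so that $S_1(\bu)\ll P^\ve\ell^2D^3U^{-7}$. Thus a cone with
$O(B^{3+\ve})$ integer vectors of length at most $B$ contributes
$O(P^{3+\ve}/U)$.

If $\Res(\Delta,G_\bu)=0$ and $S_1(\bu)\neq0$, then $\bu$ is orthogonal to
an irrational vertex, and so to two vertices. By \eqref{diag}, $\DD$ does
not vanish identically on the five-dimensional space orthogonal to two
vertices. All the $\bu$ that remain therefore lie on a fixed cone of
dimension $4$. Lemma \ref{growth} disposes of them, apart from those in
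$\Pi^\perp$ for a rational plane $\Pi$. Two such spaces meet in dimension
at most $3$, and two planes have $O(P^2)$ integer points of size $O(P)$ in
common. It is thus enough to prove that
\begin{equation}\label{plane}
\sum_{\bu\in\Gamma}S_1(\bu)=\sum_{\x\in\Z^7\cap\Pi}w(\x/P)+O(P^{3+\ve}U^{-1/2}),
\end{equation}
where $\Gamma:=\Z^7\cap\Pi^\perp$.

\subsection{The contribution from a plane}
Define a multiplicative function $\la'_\bu$ by
$\la_\bu(d)=\sum_{n\mid d}\la'_\bu(n)(d/n)^{1/2}$. Then
$\la'_\bu(p^j)=\la_\bu(p^j)-p^{1/2}\la_\bu(p^{j-1})$, and the left side of
\eqref{plane} equals
$$
P^7\sum_nn^{-1/2}\sum_{d\equiv0\bmod n}\omega(d)d^{-4}
\sum_{\bu\in\Gamma}\la'_\bu(n)\widehat w(P\bu/d).
$$
The lattice $\Gamma$ is primitive. Its annihilator modulo $d$ is therefore
the reduction of $\Z^7\cap\Pi$, which consists of $d^3$ zeros of $\F$. So
the mean of $\la_\bu(d)$ over $\bu\in\Gamma$ is $d^{1/2}$. The mean of
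$\la'_\bu(n)$ is consequently $1$ for $n=1$ and $0$ for $n>1$.

Let $c>0$ be a small constant. For $n\leq cU$ we apply Poisson summation to
the classes of $\Gamma$ modulo $n$. Only the zero frequency survives,
because $w$ has compact support. Moreover
$\int_{\Pi^\perp}\widehat w=\int_\Pi w$ and
$\det\Gamma=\det(\Z^7\cap\Pi)$. These $n$ therefore contribute
$$
\frac{P^3}{\det\Gamma}\Big(\sum_d\omega(d)\Big)\int_\Pi w
=\sum_{\x\in\Z^7\cap\Pi}w(\x/P)+O(1).
$$
Up to a negligible error, the other $n$ contribute
$$
\ll P^3U^{-4}\sum_{\substack{\bu\in\Gamma\\0<|\bu|\leq P^\ve U}}\
\sum_{cU<n\leq2D}\frac{|\la'_\bu(n)|}{n^{3/2}}.
$$
Suppose that $\Res(\Delta,G_\bu)\neq0$. For good primes not dividing this
resultant, Lemmas \ref{geom}(i) and \ref{prime}(ii) give
$\la_\bu(p)=p^{1/2}+O(p^{-1/2})$. Hence $\la'_\bu$ satisfies \eqref{pj},
and the inner sum is $O(P^\ve\ell^2U^{-1/2})$. Such $\bu$ contribute
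$O(P^{3+\ve}U^{-1/2})$. The other $\bu\in\Gamma$ lie in finitely many
subspaces of dimension at most $3$, since no vertex belongs to $\Pi$. As
$\la'_\bu$ also satisfies \eqref{crude}, they contribute $O(P^{3+\ve}/U)$.
This proves \eqref{plane}, and with it Theorem \ref{t2}.

\section{Proof of Theorem \ref{t3}}

We use the delta method in the form given by Heath-Brown
\cite[Theorem 1 and Lemmas 4, 5, 9]{hb96}. For $Q>1$, the characteristic
function of $n=0$ on $\Z$ equals
$$
c_QQ^{-2}\sum_{q\geq1}\sum_{\substack{a\bmod q\\(a,q)=1}}e_q(an)h(q/Q,n/Q^2),
$$
with $c_Q=1+O(Q^{-N})$. The smooth function $h(x,y)$ vanishes unless
$x\leq\max\{1,2|y|\}$, and
\begin{equation}\label{h}
\partial_x^i\partial_y^jh(x,y)\ll x^{-1-i-j}\big(x^N+\min\{1,(x/|y|)^N\}\big).
\end{equation}
Fix a smooth function $\psi$ supported in $[-1/2,1/2]$ with $\psi(0)=1$.
Then $\int\psi(y)h(x,y)\dd y=1+O(x^N)$ for $x\leq1$.

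Only vectors with $|\m|\ll H$ occur in $S_2$. Write $\m=k\bc$ with $k\geq1$
and $\bc$ primitive, and put
$$
\bt:=(-c_2,c_1),\qquad Q:=D^{1/2}|\bc|.
$$
We have $\F(\x)\in\Z\m$ if and only if $k\mid\F(\x)$ and $F_\bt(\x)/k=0$.
We apply the delta method to the last equation, after inserting the
redundant factor $\psi(F_\bt(\x)/kQ^2)$. Put
$$
\Phi_q(\n):=\frac1D\,\omega_0\Big(\frac{\bc\cdot\n}{kQ^2}\Big)
\psi\Big(\frac{\bt\cdot\n}{kQ^2}\Big)h\Big(\frac qQ,\frac{\bt\cdot\n}{kQ^2}\Big).
$$
Let $\mathcal{A}$ be the set of $\bal\in(\Q/\Z)^2$ such that
$k\bal=a\bt/q$ for some $a$ coprime to $q$. Equivalently, $\bal\cdot\m=0$
and $k\bal$ has order $q$. The sum
$k^{-2}\sum_{\bal\in\mathcal{A}}e(\bal\cdot\n)$ equals
$\sum_ae_q(a\,\bt\cdot\n/k)$ if $k\mid\n$, and it vanishes otherwise.
Poisson summation modulo $r:=qk$ now shows that the contribution of $\m$ to
$S_2$ is
\begin{equation}\label{Sm}
\frac{c_Q}{kQ^2}\sum_{q\leq Q}\sum_{\bu\in\Z^7}r^{-3}K_\bu(q,k)I_q(\bu),
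\end{equation}
where
\begin{align*}
K_\bu(q,k)&:=\frac1{kr^4}\sum_{\bal\in\mathcal{A}}\sum_{\bb\bmod r}
e\big(\bal\cdot\F(\bb)+\bu\cdot\bb/r\big),\\
I_q(\bu)&:=\int_{\R^7}w(\x/P)\Phi_q(\F(\x))e(-\bu\cdot\x/r)\dd\x.
\end{align*}

\subsection{The case $\bu=\zero$}
Define
$$
f(\m):=\int\omega(y)J(y\m/P^2)\dd y.
$$
This function is bounded and supported on $|\m|\ll H$, and
$f(\zero)=\J(w)$. We have $I_q(\zero)=P^3\int J(\n/P^2)\Phi_q(\n)\dd\n$.
Substitute $\n=y\m+y'kD\bt$, with Jacobian $k^2Q^2$, and note that
$kD|\bt|\ll P^2$. The H\"older continuity of $J$ and the properties of $h$
give
$$
I_q(\zero)=k^2Q^2P^3\big(f(\m)+O((q/Q)^{1-\ve})\big).
$$
Group the $\bal$ by their order $n$ and their direction
$\bta\in\PP^1(\Z/n\Z)$. The terms of \eqref{Sm} with $\bu=\zero$ become
$$
c_QP^3\sum_{n\geq1}\ \sum_{\bta:\,n\mid\bta\cdot\m}\gamma(n,\bta)
\big(f(\m)+O((q/Q)^{1-\ve})\big),\qquad q=\frac n{\gcd(n,k)}.
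$$
Here the terms with $q>Q$ have been added at the cost of the error term.
For each $n$ there are $O(k^\ve\gcd(n,k))$ points $\bta$. By \eqref{gamma},
with $\ve/2$ in place of $\ve$, the error is $O(P^{3+\ve}/Q)$. Its sum over
$\m$ is $O(P^{3+\ve}HD^{-1/2})$.

We are left with $P^3$ times
$$
\sum_{n,\bta}\gamma(n,\bta)\sum_{\substack{\m\neq\zero\\n\mid\bta\cdot\m}}f(\m).
$$
By the same count of $\bta$, the terms with $n>P^{10}$ contribute
$O(P^{-3})$. For the others Poisson summation turns the inner sum into
$$
-f(\zero)+\frac1n\sum_{\ba\in\Z\bta+n\Z^2}\widehat f(\ba/n),\qquad
\widehat f(\bxi)=\int\omega(y)\frac{P^4}{y^2}I\Big(-\frac{P^2\bxi}y,\zero\Big)\dd y.
$$
By \eqref{tail}, the term $-f(\zero)$ contributes
$-\Sing\J(w)+O(P^{-5})$.

The normalisation of $w$ ensures that $\widehat f(\ba/n)=0$ whenever
$\Delta(\ba)=0$. For $\ba=\zero$ this holds because $\widehat w(\zero)=0$.
Otherwise $F_\ba$ is invariant under translation along a rational vertex,
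while $w$ has integral zero on every line in that direction. For the other
$\ba$ we have $\widehat f(\ba/n)\ll H^{-1}n^3|\ba|^{-3}$, by \eqref{I1}.
Write $n=gs$ as in \eqref{gamma}. Then $g\mid\Delta(\ba)$, and for given
$\ba$ and $n$ there are $O(\gcd(a_1,a_2)^{1+\ve})$ points $\bta$. The
contribution of these $\ba$ is therefore
$$
\ll\frac{P^\ve}H\sum_{\Delta(\ba)\neq0}\frac{\gcd(a_1,a_2)^{1+\ve}}{|\ba|^3}
\sum_{g\mid\Delta(\ba)}\ \sum_{\substack{s\in\mathcal{S}\\s\leq P^{10}}}s^{-1/2}
\ll\frac{P^\ve}H.
$$
In the range \eqref{range} both $P^3HD^{-1/2}$ and $P^3/H$ are at most
$PH^{7/2}$. Hence $\bu=\zero$ contributes
$-\Sing\J(w)P^3+O(H^{7/2}P^{1+\ve})$ to $S_2$.

\subsection{Estimates for $\bu\neq\zero$}
Put $V:=H^{1/2}$ and $\eta:=\eta(\bt)$.

\begin{lem}\label{integral}
The terms with $|\bu|>P^\ve V$ are negligible. For $\bu\neq\zero$ and
$1\leq q\leq Q$ we have
$$
|I_q(\bu)|+\Big|q\frac{\partial}{\partial q}I_q(\bu)\Big|\ll
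\frac{Q}{qD}\cdot\frac{(Pr)^{7/2}}{V^{1/2}|\bu|^3}\Big(\frac qQ+\eta\Big)^{-1/2}.
$$
\end{lem}

\begin{proof}
Let $x=q/Q$ and $Z=PV/r$, so that $Z\geq H/|\m|\gg1$. By \eqref{h}, the
Fourier transform of $\psi(y)h(x,y)$ at the frequency $z/x$ is
$O((1+|z|)^{-N})$. Fourier inversion in both variables of $\Phi_q$ gives
$$
I_q(\bu)\ll\frac{P^7}{xD}\int_{\R^2}
\frac{|I(\bbe,P\bu/r)|}{(1+|z_1|+|z_2|)^N}\dd z_1\dd z_2,\qquad
\bbe=Z\,\frac{xz_1\bc+z_2\bt}{|\bc|}.
$$
Since $P|\bu|/r=Z|\bu|/V$, it follows from \eqref{I2} that
$I_q(\bu)\ll P^{O(1)}(|\bu|/V)^{-N}$. This proves the first assertion.

Together, \eqref{I1} and \eqref{I2} give
$I(\bbe,\bxi)\ll|\bxi|^{-3}\sum_L|L(\bbe)|^{-1/2}$, where $L$ runs over the
real linear factors of $\Delta$. The integral of $|L(\bbe)|^{-1/2}$ against
the weight above is
$$
\ll Z^{-1/2}\Big(\frac{x|L(\bc)|+|L(\bt)|}{|\bc|}\Big)^{-1/2}
\ll Z^{-1/2}(x+\eta)^{-1/2},
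$$
because $\bc$ and $\bt$ are orthogonal and of equal length. This proves the
bound for $I_q(\bu)$.

For the derivative, substitute $\x=q\x'$, which removes $q$ from the
exponential. Then $q\,\partial I_q/\partial q$ is a sum of three integrals
of the original shape. In the first $w$ is replaced by
$7w+\x\cdot\nabla w$, in the second $\omega_0(y)$ by $2y\omega_0'(y)$, and
in the third $\psi h$ by $(x\partial_x+2y\partial_y)(\psi h)$. In view of
\eqref{h}, the same argument applies to each.
\end{proof}

Call $\bc$ \emph{exceptional} for $\bu$ if $\bt$ is both a root of $\Delta$
and a multiple root of $G_\bu$. Call it \emph{ordinary} if
$\Delta(\bt)\neq0$ and the integer $G_\bu(\bt)$ is not a square.

\begin{lem}\label{arith}
Let $0<|\bu|\leq P$. If $\bc$ is not exceptional, then
\begin{equation}\label{K1}
\sum_{q,k\leq P^2}\frac{|K_\bu(q,k)|}{qk}\ll P^\ve\ell^2.
\end{equation}
For exceptional $\bc$ this holds with $q^2k$ in the denominator. If $\bc$
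is ordinary and $x,k\leq P^2$, then
\begin{equation}\label{K2}
\sum_{q\leq x}K_\bu(q,k)\ll P^\ve\ell^2\big(xk\min\{g,x\}\big)^{1/2},
\qquad g:=\gcd(\Delta(\bt),G_\bu(\bt)).
\end{equation}
\end{lem}

\begin{proof}
The set $\mathcal{A}$ is the product of its $p$-primary parts and is stable
under multiplication by units. Hence $K_\bu$ is multiplicative in the pair
$(q,k)$. From the definition,
$K_\bu(1,p^\kappa)=p^{-\kappa/2}\la_\bu(p^\kappa)$. For $i\geq1$ and
$j=i+\kappa$ we have
$$
K_\bu(p^i,p^\kappa)=p^{-\kappa-4j}
\sum_{\substack{\bta\in\PP^1(\Z/p^j\Z)\\\bta\equiv\bt\bmod p^i}}T_{p^j}(\bta,\bu).
$$
Put $v=\min\{i,\nu_p(\Delta(\bt))\}$. Since $\Delta$ is separable, the mean
of $|\Delta(\bta)|_p^{-1/2}$ over $\bta\equiv\bt\bmod p^i$ is
$O(p^{v/2})$. Lemmas \ref{gauss}, \ref{prime} and \ref{local} therefore
give the following facts.
\begin{enumerate}
\item[(a)] For $i,\kappa\geq0$ we have
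$K_\bu(p^i,p^\kappa)\ll|\ell|_p^{-2}p^{(i+\kappa+v)/2}$, and this sum
vanishes unless $v\leq\nu_p(G_\bu(\bt))+C_p$. Also
$K_\bu(1,p)\ll|\ell|_p^{-2}$.
\item[(b)] If $p$ is good and $p\nmid\ell\Delta(\bt)$, then
$K_\bu(p,1)=(\frac{G_\bu(\bt)}p)$. If moreover $p\nmid G_\bu(\bt)$, then
$K_\bu(p^i,1)=0$ for $i\geq2$.
\item[(c)] Suppose that $\Delta(\bt)=G_\bu(\bt)=0$, that $p$ is good, and
that $\bt$ is a simple root of $G_\bu$ modulo $p$. Then $K_\bu(p,1)\ll1$,
and all the other sums with $i\geq1$ vanish.
\end{enumerate}
For (c), note that $\nu_p(G_\bu(\bta))=\nu_p(\Delta(\bta))$ whenever
$\bta\equiv\bt\bmod p$, so that Lemma \ref{gauss}(ii) forces $j=1$.

Consider the Euler product for $\sum|K_\bu(q,k)|(qk)^{-1-\ve}$. By (a),
every factor is $O(|\ell|_p^{-2})$. If $\bc$ is not exceptional, then the
factor is $1+O(p^{-1-\ve})$ for all $p$ not dividing a certain non-zero
integer of size $P^{O(1)}$. This follows from (a) and (b) when
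$\Delta(\bt)$ and $G_\bu(\bt)$ are not both zero, and from (a) and (c)
otherwise. Thus \eqref{K1} holds. With the denominator $q^2k$, fact (a)
alone suffices for every $\bc$.

For \eqref{K2} write $q=q_1q_2$, where $q_2$ is the part of $q$ composed of
bad primes and primes dividing $k\Delta(\bt)G_\bu(\bt)$. There are
$O(P^\ve)$ values of $q_2$. By (a) and (b),
$$
K_\bu(q,k)=\mu^2(q_1)\Big(\frac{G_\bu(\bt)}{q_1}\Big)K_\bu(q_2,k),\qquad
K_\bu(q_2,k)\ll P^\ve\ell^2\big(q_2k\min\{g,x\}\big)^{1/2}.
$$
We apply Lemma \ref{grh}(i) to the sum over $q_1\leq x/q_2$.
\end{proof}

\subsection{Summation over $\bc$ and $\bu$}
By Lemma \ref{integral} and partial summation, the terms with
$\bu\neq\zero$ contribute
\begin{equation}\label{total}
\ll1+\frac{P^{7/2}}{DV^{1/2}}\sum_{0<|\bu|\leq P^\ve V}\frac1{|\bu|^3}
\sum_{|\bc|\ll H}\Sigma(\bc,\bu)
\end{equation}
to $S_2$. Here
$$
\Sigma(\bc,\bu):=\frac1Q\sum_{k\ll H/|\bc|}\sum_{R\leq Q}(Rk)^{-1/2}
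\Big(\frac RQ+\eta\Big)^{-1/2}
\max_{x\leq2R}\Big|\sum_{R\leq q<x}K_\bu(q,k)\Big|,
$$
and $R$ runs over powers of $2$. Put $W:=H^{1/2}D^{-1/4}$, so that
$W\leq1$. Discarding $\eta$ and using \eqref{K1}, we obtain
\begin{equation}\label{B1}
\Sigma(\bc,\bu)\ll P^\ve\ell^2W/|\bc|
\end{equation}
for non-exceptional $\bc$. An exceptional $\bc$ is bounded, and
\eqref{B1} holds for it with an extra factor $Q\ll D^{1/2}$. For ordinary
$\bc$, \eqref{K2} gives
\begin{equation}\label{B2}
\Sigma(\bc,\bu)\ll P^\ve\ell^2\frac{W^2}{|\bc|^2}
\Big(\frac{\min\{g,Q\}}\eta\Big)^{1/2}.
\end{equation}

\begin{lem}\label{csum}
Let $0<|\bu|\leq P$. Suppose that $G_\bu$ is not a square and that $\bu$ is
orthogonal to exactly $\sigma$ of the $\bv_i$. Then the sum of
$\Sigma(\bc,\bu)$ over non-exceptional $\bc$ with $|\bc|\ll H$ is
$O(P^\ve\ell^2WV^{\min\{\sigma,3\}})$.
\end{lem}

\begin{proof}
Let $M$ be the number of primitive $\bt$, up to sign, for which
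$|\bt|\leq C$ and $G_\bu(\bt)$ is a square. We bound $M$ by Gallagher's
larger sieve \cite{gal}. Take $E$ as in \eqref{nonsquare}. For $p\nmid E$
these $\bt$ occupy at most $p/2+O(p^{1/2})$ points of $\PP^1(\FF_p)$, by
Weil's bound. Any two of them have a non-zero determinant of size at most
$C^2$. Counting the pairs that are congruent modulo $p$ therefore gives
$$
2M^2\log C\geq\sum_{\substack{p\leq y\\p\nmid E}}
\Big(\frac{M^2}{p/2+O(p^{1/2})}-M\Big)\log p
\geq M^2\big(2\log y-O(\log\log P)\big)-O(My).
$$
With $y=CP^\ve$ we find that $M\ll CP^\ve$. Only $O(1)$ vectors $\bc$ have
$\Delta(\bt)=0$. By \eqref{B1}, the $\bc$ that are neither ordinary nor
exceptional thus contribute $O(P^\ve\ell^2W)$.

For ordinary $\bc$, factor $\Delta=\Delta_1\Delta_2$ over $\Z$, where
$\Delta_1$ has degree $\sigma$ and divides $G_\bu$. Then
$g\leq|\Delta_1(\bt)|g_2$, where $g_2:=\gcd(\Delta_2(\bt),G_\bu(\bt))$
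divides $\Res(\Delta_2,G_\bu)\neq0$. Since $\Delta_1(\bt)\ll V^{2\sigma}$
and $Q\ll D^{1/2}H\leq V^6$, we have
$$
\min\{g,Q\}^{1/2}\ll V^{\min\{\sigma,3\}}g_2^{1/2}.
$$
Divide the ordinary $\bc$ into $O(P^\ve)$ classes. In each class we fix
$g_2$, the image of $\bt$ in $\PP^1(\Z/g_2\Z)$, which is a root of
$\Delta$, dyadic ranges $|\bc|\asymp C$ and $\eta\asymp\eta_0$, and the
real factor $L$ that minimises $|L(\bt)|$. The $\bt$ in one class are
primitive vectors of a lattice of index $g_2$. They lie in a rectangle of
area $O(\eta_0C^2)$ centred at the origin, and so there are
$O(1+\eta_0C^2/g_2)$ of them. If $\eta_0C^2\leq g_2$ we apply \eqref{B1}.
Otherwise \eqref{B2} bounds the contribution of the class by
$$
\ll P^\ve\ell^2W^2V^{\min\{\sigma,3\}}(\eta_0/g_2)^{1/2}.
$$
This suffices, since $W\leq1$ and $\eta_0\ll1$.
\end{proof}

It remains to sum over $\bu$. If a cone contains $O(B^{\delta+\ve})$
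primitive vectors of length at most $B$, then its integer vectors satisfy
$$
\sum_{0<|\bu|\leq P^\ve V}\frac{\ell^2}{|\bu|^3}\ll P^\ve V^{\max\{\delta-3,0\}}.
$$
We apply this to the double sum in \eqref{total} in three cases.

The $\bu$ in Lemma \ref{csum} lie in finitely many subspaces of dimension
$7-\sigma$. With non-exceptional $\bc$ they contribute
$O(P^\ve WV^{\max\{4-\sigma,0\}+\min\{\sigma,3\}})$.

If $G_\bu$ is a square we may take $\delta=4$. By \eqref{B1}, the
non-exceptional $\bc$ then contribute $O(P^\ve WHV)$.

If $\bu$ has an exceptional $\bc$, then $G_\bu$ has a double root at one of
finitely many fixed rational points. Such $\bu$ lie on a cone of dimension
$5$ inside $\DD=0$, and Lemma \ref{growth} allows us to take $\delta=4$.
The exceptional $\bc$ thus contribute $O(P^\ve WD^{1/2}V)$.

Since $H=V^2$ and $D^{1/2}\leq V^3$, all three contributions are
$O(P^\ve WV^4)$. Therefore \eqref{total} is
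$$
\ll P^{7/2+\ve}D^{-1}V^{7/2}W=P^{7/2+\ve}D^{-5/4}H^{9/4}=H^{7/2}P^{1+\ve}.
$$
This completes the proof of Theorem \ref{t3}, and so of Theorem \ref{t1}.

\end{document}
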